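\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NU}{\mathcal{NU}}
\newcommand{\NH}{\mathcal{NH}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title[Non-unique tangent cones]{Dimension of the set of non-unique tangent cones in non-collapsed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

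\begin{abstract}
Colding and Naber conjectured that, in an $n$-dimensional non-collapsed Ricci limit space, the points with non-unique tangent cones form a set of Hausdorff dimension at most $n-3$, and the points with non-homeomorphic tangent cones a set of Hausdorff dimension at most $n-5$. We disprove both conjectures: the two sets can have Hausdorff dimension $n-2$, the first for every $n\ge3$ and the second for every $n\ge5$. We then show that both conjectured bounds do hold for the topological dimension, on every non-collapsed $\RCD(K,n)$ space without boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the set of points at which a non-collapsed space $X$ with a lower Ricci curvature bound has more than one tangent cone. We write $\NU(X)$ for the set of points with two non-isometric tangent cones, and $\NH(X)\subseteq\NU(X)$ for the set of points with two non-homeomorphic tangent cones. Our first main result is that both sets can be as large in dimension as the whole singular set.

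\begin{Thm}\label{Thm: Hausdorff} (Hausdorff dimension theorem).
There are pointed Gromov--Hausdorff limits $X$ of complete $n$-manifolds with $\Ric\ge0$ and uniformly Euclidean volume growth such that:
\begin{enumerate}
\item $\dim_{\HH}\NU(X)=n-2$, for any given $n\ge3$;
\item $\dim_{\HH}\NH(X)=n-2$, for any given $n\ge5$.
\end{enumerate}
\end{Thm}

This disproves two conjectures of Colding and Naber \cite[Section 1]{CN13}, which predict that
\begin{equation}\label{Eq: conjectures}
\dim_{\HH}\NU(X)\le n-3,\qquad \dim_{\HH}\NH(X)\le n-5
\end{equation}
for every non-collapsed Ricci limit space. These values are attained by the examples of \cite{CN13}, which have one exceptional point in dimension $3$ or $5$, after multiplying by a Euclidean factor. In the positive direction, Cheeger, Jiang and Naber proved that $\HH^{n-2}(\NU(X))=0$ \cite{CJN21}. Bru\`e, Pigati and Semola proved that $\NH(X)$ is empty for $n\le4$ and, in general, that it contains no point all of whose tangent cones split $\R^{n-4}$ \cite{BPS24}. To our knowledge, the first conjecture was open for all $n\ge3$ and the second for all $n\ge5$. The value $n-2$ is optimal, since it bounds the dimension of the singular set \cite{CC97}. So are the two ranges of $n$, since in lower dimensions the sets are empty.

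Our second main result is that \eqref{Eq: conjectures} becomes true for the topological (covering) dimension, which we denote by $\dim$.

\begin{Thm}\label{Thm: topological} (Topological dimension theorem).
Let $(X,\dd,\HH^n)$ be a non-collapsed $\RCD(K,n)$ space without boundary. Then $\dim\NU(X)\le n-3$ if $n\ge3$, and $\dim\NH(X)\le n-5$ if $n\ge5$.
\end{Thm}

The products just mentioned show that these bounds are sharp. For Ricci limits the first one also follows from \cite{CJN21}, whereas the second appears to be new even in that case. We deduce them from the three-dimensional stability theorem of Deng and Pigati \cite{DP25} and the following statement.

\begin{Thm}\label{Thm: strata} (Dimension of the weak strata).
Let $(X,\dd,\HH^n)$ be a non-collapsed $\RCD(K,n)$ space and let $0\le k<n$. Let $\WW^k$ be the set of points at which \emph{some} tangent cone does not split $\R^{k+1}$. Then $\dim\WW^k\le k$.
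\end{Thm}

The usual stratum, where \emph{no} tangent cone splits $\R^{k+1}$, has Hausdorff dimension at most $k$ \cite{CC97,DPG18}. In contrast, the examples for Theorem~\ref{Thm: Hausdorff} (1) have $\dim_\HH\WW^0=n-2$.

\subsection{Outline of the proof}
For Theorem~\ref{Thm: strata}, our starting point is the mechanism by which Deng and Pigati \cite[Section 4]{DP25} prevent singularities of type $C(\mathbb{RP}^2)$ from accumulating. In a cone containing no line the density jumps up away from the tip, so other points of the same kind cannot be seen at the scales where the space resembles that cone.

At a point of $\WW^k$ this information is available only along a sequence of scales. At each such scale it confines the other almost conical points to a thin neighborhood of a $k$-plane, as in the cone splitting argument of \cite{ChN13}. In Section~\ref{sec: topological} we show that this is enough to push any map into $\R^{k+1}$ off a given value, one scale at a time. This proves Theorem~\ref{Thm: strata}.

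In a counterexample to \eqref{Eq: conjectures}, exceptional points can multiply only at scales where the space almost splits, and the density has to stay almost constant. We therefore alternate two kinds of regions. In a \emph{neck}, the space is close to a cone whose cross-section varies slowly, as in \cite{CN13}; this produces the different tangent cones. In a \emph{block} of size $R$, the space is close to $\R^{n-2}$ times a two-dimensional cone, and about $R^d$ conical points sit along the edge, where $d<n-2$ is arbitrary. Each of them is then replaced by a new neck and a new block.

The necks are very long, so everything depends on making the cones of a block, and the size of its conical points, independent of $R$. This is the content of the main lemma in Section~\ref{sec: main}. We stretch the edge directions by a superharmonic potential with a source at each prospective conical point. This gives a definite amount of positive Ricci curvature near every source, and the curvature of the two-dimensional factor absorbs the errors. In Section~\ref{sec: Hausdorff} we assemble the pieces. To change the topology of the tangent cones, we shrink the two Veronese surfaces of $\Sp^4$ to points through metrics of positive Ricci curvature.

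The idea of placing many bubbles along a singular stratum goes back to Perelman \cite{P97} and Menguy \cite{M00}. Cantor sets of singular points on convex hypersurfaces appear in \cite{LN20}, and a tree of alternating necks and blocks is used, in a collapsed setting, in \cite{BNS25}.

\section{Preliminaries}

We write $C(Z)$ for the metric cone over $Z$, and $C(h)$ for the cone $dr^2+r^2h$ over a Riemannian metric $h$ on $\Sp^{n-1}$. Throughout the constructions $n\ge3$, and $v_n$ is the volume of the unit sphere $\Sp^{n-1}$. For $\beta\in(0,1)$ we set
\[
E_\beta:=\R^{n-2}\times C(\Sp^1_\beta),
\]
where $\Sp^1_\beta$ is the circle of length $2\pi\beta$. This cone is homeomorphic to $\R^n$, and its cross-section has volume $\beta v_n$.

\subsection{Tangent cones}
We use the following facts from \cite{DPG16,DPG18,K15}. Pointed non-collapsed $\RCD(K,n)$ spaces with a lower bound on the volume of the unit ball form a compact class, on which the volume is continuous. Every tangent cone at a point $x$ is a cone $C(Z)$ over a non-collapsed $\RCD(n-2,n-1)$ space, and the \emph{density} $\theta(x):=\HH^{n-1}(Z)$ depends only on $x$. The set of tangent cones at $x$ is compact and connected, being the limit set of a precompact continuous curve. If $X$ has no boundary, then neither do its tangent cones \cite[Theorem 1.6]{BNS22}.

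\begin{Thm}\label{Thm: DP} (Topological stability \cite[Theorem 1.3]{DP25}).
Let $Z_i\to Z$ be a Gromov--Hausdorff convergent sequence of compact non-collapsed $\RCD(-2,3)$ spaces without boundary, with volume bounded away from zero. Then $Z_i$ is homeomorphic to $Z$ for large $i$.
\end{Thm}

By the splitting theorem \cite{G13}, a non-collapsed $\RCD(0,n)$ cone $(Y,o)$ is a product $\R^l\times Y'$, where $(Y',o')$ is a cone containing no line. We call $\R^l\times\{o'\}$ the \emph{spine} of $Y$. The next lemma is the standard fact behind the density jump used in \cite{DP25}.

\begin{Lem}\label{Lem: jump} (Density jump).
If $y\in Y$ is not in the spine, then $\theta(y)>\theta(o)$, and $Y$ is not a cone with vertex $y$.
\end{Lem}
\begin{proof}
By Bishop--Gromov, $\theta(y)\ge\theta(o)$. By \cite{DPG16}, equality holds exactly when $Y$ is a cone with vertex $y$. In that case the segment from $y$ to $o$ extends beyond $o$, so the ray from $o$ through $y$ extends to a line. Its projection to $Y'$ must be constant, so $y$ is in the spine.
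\end{proof}

\subsection{Conformal changes}
On an $n$-manifold we have
\begin{equation}\label{Eq: conformal}
\Ric_{e^{2u}g}=\Ric_g-(n-2)\nabla^2u-(\Delta u)g-(n-2)\big(|du|^2g-du\otimes du\big).
\end{equation}

\begin{Lem}\label{Lem: min}
Let $M:\R^2\to\R$ be smooth and concave, with partial derivatives $M_0,M_1\ge0$ and $M_0+M_1=1$. If $u=M(u_0,u_1)$, then
\[
\Ric_{e^{2u}g}\ge M_0\Ric_{e^{2u_0}g}+M_1\Ric_{e^{2u_1}g}.
\]
\end{Lem}
\begin{proof}
We have $du=\sum M_i\,du_i$ and $\nabla^2u\le\sum M_i\nabla^2u_i$. Moreover, for each vector $V$, the expression $|du|^2|V|^2-du(V)^2$ is convex in $du$.
\end{proof}

The lemma applies to convex combinations. It also applies to a \emph{smoothed minimum} $\frac12(u_0+u_1-\vartheta(u_0-u_1))$, where $\vartheta$ is smooth, convex, and equal to $|\cdot|$ outside an arbitrarily small interval.

\subsection{Admissible metrics and necks}
For a metric $h$ on $\Sp^{n-1}$ with positive Ricci curvature, let $\nu(h)$ be the largest volume of a constant multiple of $h$ having $\Ric\ge n-2$. The function $\nu$ is scale invariant and continuous in the $C^2$ topology.

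\begin{Def} (Admissible metric).
We call $h$ \emph{admissible} if it is joined to a round metric by a smooth path of metrics with positive Ricci curvature along which $\nu>\vol(h)$.
\end{Def}

An admissible metric satisfies $\Ric_h>(n-2)h$. If $h$ is admissible, so is $\lambda^2h$ for $\lambda\le1$ and for $\lambda$ slightly larger than $1$. Round metrics of radius less than $1$ are admissible. The following is a version of the construction in \cite{CN13} with exactly conical ends.

\begin{Lem}\label{Lem: neck} (Necks).
Let $h,h'$ be admissible, with $\vol(h)>\vol(h')$. There is a metric with $\Ric\ge0$ on $\R\times\Sp^{n-1}$ with one end isometric to a punctured neighborhood of the vertex of $C(h)$, and the other to a neighborhood of infinity in $C(h')$.
\end{Lem}
\begin{proof}
Define $\lambda<1$ by $\lambda^{n-1}\vol(h)=\vol(h')$. Concatenate the two paths and normalize the volume to be $\vol(h)$. We obtain metrics $h_s$, equal to $h$ for $s\le1$ and isometric to $\lambda^{-2}h'$ for $s\ge2$, with $\Ric_{h_s}>(n-2)\lambda^2h_s$. After an isotopy \cite{M65}, their volume form does not depend on $s$.

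Choose a smooth nonincreasing $p$ with $p=1$ on $(-\infty,0]$, $p=\lambda$ on $[3,\infty)$, and $p'<0$ on $[1,2]$. We take $p(1)$ so close to $\lambda$ that $\Ric_{h_s}>(n-2)p(s)^2h_s$ for all $s$. Consider
\[
e^{2u(\tau)}(d\tau^2+h_{\veps\tau}),\qquad u'(\tau)=p(\veps\tau).
\]
Its ends are as required. The slices of $d\tau^2+h_{\veps\tau}$ are minimal and have second fundamental form $O(\veps)$. Hence, by \eqref{Eq: conformal}, the radial, mixed, and tangential parts of the Ricci tensor are
\[
-(n-1)\veps p'+O(\veps^2),\qquad O(\veps),\qquad \Ric_{h_s}-\big((n-2)p^2+\veps p'\big)h_s+O(\veps),
\]
where $s=\veps\tau$. The errors vanish unless $s\in[1,2]$, and there $-p'$ has a positive lower bound. Thus $\Ric\ge0$ for small $\veps$.
\end{proof}

\begin{Lem}\label{Lem: filling}
Let $h$ be admissible. Suppose that a complete manifold with $\Ric\ge0$ contains an annulus $\{r_0\le r\le r_1\}$ of $C(h)$, whose inner boundary bounds a compact domain $D$ on the other side. Then $\diam D\le6r_0$. If $r_1\ge100r_0$ and $x\in D$, then the balls of radius $r_1/10$ around $x$ and around the vertex of $C(h)$ are $Cr_0$-close in the pointed Gromov--Hausdorff sense, for a universal $C$.
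\end{Lem}
\begin{proof}
The boundary of $D$ has mean curvature $(n-1)/r_0$. By Riccati comparison, each inward normal geodesic has a focal point within distance $r_0$, so $D$ lies within distance $r_0$ of $\partial D$. Also, $\diam\partial D\le\pi r_0$ by Myers' theorem. This proves the first claim. Collapsing $D$, or $\{r\le r_0\}\subset C(h)$, to a point changes distances by at most $6r_0$. In the two quotients, the balls of radius $r_1/5$ around that point are isometric.
\end{proof}

\subsection{Convex cones and edges}\label{subsec: edges}
Here and in Section~\ref{sec: main} we set $k:=n-2$ and use coordinates
\[
Y=(t,x,z)\in\R^k\times\R^2\times\R,\qquad y=(t,x),\qquad \xi=(x,z).
\]
We identify $\R^k$ with $\{\xi=0\}$, and $D$ denotes Euclidean derivatives. For $\Lambda\ge1$ and $\eta\in[0,1]$, let $|y|_\eta:=(|x|^2+\eta^2|t|^2)^{1/2}$. The graph $\{z=\Lambda|y|_\eta\}$ bounds a convex cone. For $\eta=0$ it is isometric to $E_\beta$, where $\beta=(1+\Lambda^2)^{-1/2}$. For $\eta>0$ it is a cone $C(h_{\Lambda,\eta})$ with smooth cross-section. Volumes and intrinsic distances of convex hypersurfaces vary continuously, so these cones and the volumes of their cross-sections depend continuously on $(\Lambda,\eta)$, up to $\eta=0$.

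\begin{Lem}\label{Lem: convex admissible}
If $(1+\Lambda^2)^{-1/2}<2^{-n}$ and $0<\eta\le1$, then $h_{\Lambda,\eta}$ is admissible.
\end{Lem}
\begin{proof}
Every metric of this family is induced on a hypersurface of $\Sp^n$ with definite second fundamental form. It therefore has sectional curvature greater than $1$, and $\nu>\vol$. By Crofton's formula, the boundary area of a spherical convex body is monotone under inclusion, so the volume is nonincreasing in both parameters. Now decrease $\Lambda$ to $1$, and then increase $\eta$ to $1$, ending at the round metric $h_{1,1}$. Along the first leg the volume does not decrease. Along the second it is at least $\vol(h_{1,1})=2^{-(n-1)/2}v_n$, while $\vol(h_{\Lambda,\eta})<2^{-n}v_n$.
\end{proof}

We will also consider graphs in $\R^{n+1}$ with the metric induced by
\begin{equation}\label{Eq: ambient}
G=e^{2a}|dt|^2+e^{2b}|d\xi|^2,
\end{equation}
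where $a,b$ are smooth functions of $Y$. A graph $z=\varphi(|x|)$ with $\varphi'(0)>0$ has an edge along $\R^k$. The next lemma allows us to round it off at a variable scale $|\tau|$.

\begin{Lem}\label{Lem: rounding} (Rounding an edge).
For each $A\ge1$ there is $\delta=\delta(n,A)>0$ with the following property. Let $y_0=(t_0,x_0)$ and assume that:
\begin{enumerate}
\item $\varphi(0)=0$, $A^{-1}\le\varphi'\le A$, $0\le s\varphi''(s)\le A$, and $s^2|\varphi'''(s)|\le A$;
\item on the Euclidean ball $B$ of radius $1/A$ around $(y_0,\varphi(|x_0|))$, the $C^3$ norms of $a,b$ are at most $A$;
\item on $B\cap\R^k$ we have $D_xa=D_xb=0$ and $\partial_za,\partial_zb\le-1/A$;
\item if $x_0\ne0$, the graph of $\varphi(|x|)$ has $\Ric\ge1/A$ over $y_0$.
\end{enumerate}
Let $\tau$ be a smooth vector-valued function of $y$ with $|\tau|+|D\tau|+|D^2\tau|\le\delta$ at $y_0$, and with $(x_0,\tau(y_0))\neq0$. Then the graph of $\Phi:=\varphi(|(x,\tau)|)$ has $\Ric\ge1/(2A)$ over $y_0$.
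\end{Lem}
\begin{proof}
The constants $c,C>0$ depend only on $n$ and $A$. Suppose first that $|x_0|\le\rho_0$ and $\delta\le\rho_0$, where $\rho_0$ is small. Put $v:=(x,\tau)$. Then
\[
D^2|v|=\frac{|dv|^2-(d|v|)^2}{|v|}+\frac{\tau\cdot D^2\tau}{|v|}.
\]
The first term is nonnegative. It is at least $1/|v|$ on a unit vector of the $x$-plane orthogonal to $x_0$. Hence, at $y_0$, we have $D^2\Phi\ge-C\delta$, and $D^2\Phi$ has an eigenvalue at least $c/\rho_0$. We also have $|D_t\Phi|\le C\delta$.

Let $\omega:=dz-d\Phi$ and let $\Gamma$ denote the Christoffel symbols of $G$. Up to a factor between $c$ and $C$, the second fundamental form of the graph on a tangent vector $V=(V_t,V_\xi)$ is $D^2\Phi(V,V)+\omega(\Gamma(V,V))$. The $\xi$-component of $\Gamma(V,V)$ is
\[
2\,db(V)V_\xi-|V_\xi|^2D_\xi b-e^{2a-2b}|V_t|^2D_\xi a.
\]
The $t$-component of $\omega$ is $O(\delta)$. As $\omega(V)=0$, it follows that $\omega(V_\xi)=O(\delta)|V|$. By (2) and (3), both $\omega(D_\xi a)$ and $\omega(D_\xi b)$ are at most $-1/A+C\rho_0$. Therefore, if $\rho_0$ is small, all principal curvatures are at least $c$ and the largest is at least $c/\rho_0$. The Gauss equation gives $\Ric\ge c^2/\rho_0-C$, and we fix $\rho_0$ so that this is at least $1$.

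If $|x_0|\ge\rho_0$, the $2$-jets of $\Phi$ and $\varphi(|x|)$ at $y_0$ are bounded in their derivatives and differ by $O(\delta)$. The claim then follows for small $\delta$ from (2), (4), and the Gauss equation.
\end{proof}

\section{Main lemma}\label{sec: main}

We now construct the blocks. It is essential that $h^-$, $h^+$, and $C_0$ below do not depend on $R$. Balls in this section are Euclidean.

\begin{Lem}\label{Lem: main} (Main lemma).
Let $0<\beta<2^{-n}$, $0<d<n-2$, and $\veps_0>0$. There are a constant $C_0\ge1$ and admissible metrics $h^\pm$, with $|\vol(h^\pm)-\beta v_n|<\veps_0$ and with $C(h^\pm)$ at pointed Gromov--Hausdorff distance less than $\veps_0$ from $E_\beta$, such that the following holds. For every sufficiently large $R$ there are a finite $5$-separated set $P\subset B_R(0)\subset\R^n$ and a smooth metric $g$ with $\Ric\ge0$ on $\R^n\setminus P$ such that:
\begin{enumerate}
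\item $\#P\ge R^d/C_0$, and each ball of radius $r\ge1$ contains at most $C_0r^d$ points of $P$;
\item each $p\in P$ has a punctured neighborhood, contained in $B_1(p)$, which is isometric to $\{0<r<1/C_0\}\subset C(h^-)$;
\item a neighborhood of infinity, disjoint from $B_{4R}(0)$, is isometric to $\{r>C_0R\}\subset C(h^+)$;
\item $g\ge e^{-2}|dy|^2$ on $B_{4R}(0)\setminus\bigcup_pB_1(p)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Define $\Lambda$ by $\beta=(1+\Lambda^2)^{-1/2}$, and put $L:=30(\Lambda+2)$. Fix $m\in(d,k)$ with $\alpha:=m-d\le1$, and fix $0<\veps<\min\{1/2,(k-m)/4\}$, small in terms of $\beta$ and $\veps_0$. The constants $c,C$, and those implicit in $O(\cdot)$, depend only on these data. We will choose small parameters $\sigma,\kappa$, then $\eta$, all independent of $R$, and finally a parameter $\mu$ depending on $R$.

Let $P\subset\R^k$ consist of the points of the lattice $5R^{1-d/k}\mathbb{Z}^k$ of norm less than $R$. Then (1) holds, because $r^kR^{d-k}\le r^d$ for $r\le R$. On $\R^{n+1}$ define
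\[
U:=\sum_{p\in P}\big(1+|Y-p|^2\big)^{-m/2},\qquad
Q:=\sum_{p\in P}\big(1+|Y-p|^2\big)^{-m/2-1}.
\]
Summing over dyadic shells by means of (1), and using Cauchy--Schwarz for the last bound, we get
\begin{equation}\label{Eq: sums}
U\le C,\qquad Q\le C(1+|\xi|)^{-2-\alpha},\qquad |DU|^2\le CUQ\le CQ.
\end{equation}
Each derivative of $U$ and $Q$ is bounded independently of $R$. On $\{|Y|\ge2R\}$, the derivatives of order $j\ge0$ of $U$ and $Q$ are $O(R^{-\alpha-j})$ and $O(R^{-2-\alpha-j})$ respectively.

\smallskip
\emph{Step 1: a metric with an edge.}
Define $\varphi$ by
\[
\varphi(0)=0,\qquad \varphi'(s)=\Lambda+\veps-\veps(1+s)^{-\alpha}.
\]
Away from the edge, the graph of $\varphi(|x|)$ is a product $\R^k\times N$, where $N$ is a convex surface. Let $\bar g=|dt|^2+g_N$ be the metric induced by the Euclidean one. In this step $\nabla$ and $\Delta$ refer to $\bar g$. Put $\rho:=|x|$ and $w^2:=1+\varphi'(\rho)^2$. The Gauss curvature of $N$ satisfies
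\begin{equation}\label{Eq: KN}
K_N=\frac{\varphi'\varphi''}{\rho w^4}\ge c(1+\rho)^{-2-\alpha}\ge cQ.
\end{equation}
The tensor $S:=\nabla^2z$ lives on $N$, where its eigenvalues are $\varphi'/(\rho w^2)$ and $\varphi''/w^4$. Thus $0\le S\le g_N/\rho$. For every $p\in\R^k$,
\[
T:=\tfrac12\nabla^2|Y-p|^2=\bar g+(\varphi-\rho\varphi')S .
\]
Since $-\veps\rho\le\varphi-\rho\varphi'\le0$, we have $\bar g-\veps g_N\le T\le\bar g$. The chain rule now gives
\begin{equation}\label{Eq: superharmonic}
\begin{gathered}
\Delta U\le-m(n-2\veps)Q+m(m+2)Q\le-cQ,\\
|\nabla^2U|\le CQ,\qquad |\nabla(zQ)|\le CQ,\qquad \nabla^2(zQ)=QS+O(Q).
\end{gathered}
\end{equation}

Let $\chi$ be a fixed cutoff function of $|Y|/R$, equal to $1$ for $|Y|\le2R$ and to $0$ for $|Y|\ge3R$. We use the ambient metric \eqref{Eq: ambient} with
\[
a:=\sigma\chi U+u,\qquad b:=-\frac{k-2}{2}\sigma\chi U+u,\qquad
u:=-\kappa\frac{|Y|^2+2Rz}{R^2}-\sigma^2zQ.
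\]
Over $\{|y|\le LR\}$ we have $|a|,|b|\le1$ and $|u|\le\veps/10$ if $\sigma,\kappa$ are small. We claim that there the induced metric $e^{2a}|dt|^2+e^{2b}g_N$ on $\R^k\times N$ satisfies
\begin{equation}\label{Eq: edge Ricci}
\Ric\ge c\,(\sigma Q+\kappa R^{-2})\,\bar g,
\end{equation}
provided that $\sigma,\kappa$ are small and $R$ is large.

Up to errors $O(|\nabla a|^2+|\nabla b|^2)$, which do not involve the curvature of $N$, the three blocks of the Ricci tensor of such a metric are
\begin{align*}
\Ric_{tt}&=-\nabla_t^2\big((k-2)a+2b\big)-\big(\Delta_ta+e^{2a-2b}\Delta_Na\big)|dt|^2,\\
\Ric_{tN}&=-\nabla_t\nabla_N\big((k-1)a+b\big),\\
\Ric_{NN}&=K_Ng_N-k\nabla_N^2a-\big(\Delta_Nb+e^{2b-2a}\Delta_tb\big)g_N.
\end{align*}
These expressions are affine in the Hessians of $a$ and $b$, so we can treat the summands separately. We have
\[
-\nabla^2u=2\kappa R^{-2}T+(2\kappa R^{-1}+\sigma^2Q)S+O(\sigma^2Q).
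\]
The sum of the first two terms is block diagonal and at least $\kappa R^{-2}\bar g$. Hence $u$ contributes at least $(\kappa R^{-2}-C\sigma^2Q)\bar g$ to the Ricci tensor.

On $\{|Y|\le2R\}$ the quadratic errors are $O(\sigma^2Q+\kappa^2R^{-2})$. The terms containing $U$ cancel in $(k-2)a+2b$, and $e^{2a-2b}=1+O(\sigma)$. By \eqref{Eq: KN} and \eqref{Eq: superharmonic}, the joint contribution of $U$ and $K_N$ is therefore at least $c\sigma Q$ in the $tt$ block, is $O(\sigma Q)$ in the mixed block, and is at least $cQ$ in the $NN$ block. For small $\sigma$ such a form is at least $\frac c2\sigma Q\,\bar g$. This gives \eqref{Eq: edge Ricci} on $\{|Y|\le2R\}$.

On $\{|Y|\ge2R\}$, the quantities $Q$, $|\nabla^2(\chi U)|$, and $|\nabla(\chi U)|^2$ are $O(R^{-2-\alpha})$. They are absorbed by $\kappa R^{-2}$ for large $R$. This proves \eqref{Eq: edge Ricci}, and we now fix $\sigma$ and $\kappa$. Note also that, along the edge $\R^k$,
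\begin{equation}\label{Eq: edge convexity}
D_xa=D_xb=0,\qquad \partial_za=\partial_zb=-2\kappa R^{-1}-\sigma^2Q.
\end{equation}

\smallskip
\emph{Step 2: rounding the edge away from $P$.}
Let $\zeta:\R^n\to[0,1]$ be smooth, equal to $1$ on $B_1(0)$ and supported in $B_2(0)$. Put $\zeta_p(y):=\zeta(y-p)$, $\zeta_\infty(y):=1-\zeta(y/4R)$, and $\eta_p:=\eta e^{a(p)-b(p)}$. For $0<\mu\le\eta$ define
\[
\tau:=\Big(\sum_p\eta_p\zeta_p\,(t-p)+\eta\zeta_\infty t,\ \ \mu\big(1-\zeta_\infty-\sum_p\zeta_p\big)\Big)\in\R^k\times\R .
\]
The cutoffs have disjoint supports, so $(x,\tau)$ vanishes exactly on $P$. Let $g$ be the metric induced by $G$ on the graph of $\Phi=\varphi(|(x,\tau)|)$. We apply Lemma~\ref{Lem: rounding} in three regions, using \eqref{Eq: edge Ricci} and \eqref{Eq: edge convexity}.

On each $B_2(p)$ we have $Q\ge c$, so the hypotheses hold with $A$ independent of $p$ and $R$. There $\tau$ has $C^2$ norm $O(\eta)$.

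On $\{4R\le|y|\le LR\}$, we first rescale all coordinates and lengths by $1/R$. Hypothesis (1) is scale invariant, and the other three again hold with $A$ independent of $R$. The rescaled $\tau$ has $C^2$ norm $O(\eta)$. We fix $\eta$, independent of $R$ and small in terms of $\beta$ and $\veps_0$, so that the lemma applies in these two regions.

On the rest of $\{|y|\le LR\}$ we have $\tau=(0,\mu)$, and the hypotheses hold with some $A=A(R)$. We choose $\mu$ accordingly.

Thus $g$ has positive Ricci curvature on $\{|y|\le LR\}\setminus P$, and it satisfies (4).

\smallskip
\emph{Step 3: the outer end.}
We keep the rescaling by $1/R$. On $\{8\le|y|\le L\}$ the graph is that of $R^{-1}\varphi(R|y|_\eta)$, which converges smoothly to $(\Lambda+\veps)|y|_\eta$ as $R\to\infty$. Its Ricci curvature has a positive lower bound independent of $R$. For large $R$ we can therefore use a cutoff to make the graph equal to that of $(\Lambda+\veps)|y|_\eta$ on $\{|y|\ge9\}$, keeping $\Ric>0$ on $\{|y|\le L\}$.

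On this part $a=b=u$, so the metric is $e^{2u}$ times that of $C(h_{\Lambda+\veps,\eta})$, whose radial coordinate is $|Y|$. The annulus $\{L/3\le|Y|\le L\}$ of this cone lies over $\{10\le|y|\le L\}$. Let
\[
u_1:=-\veps\log\frac{3|Y|}{2L}.
\]
Multiplying the cone metric by $e^{2u_1}$ gives the cone over
\[
h^+:=(1-\veps)^2h_{\Lambda+\veps,\eta},
\]
which is admissible by Lemma~\ref{Lem: convex admissible}. Since $|u|\le\veps/10$, we have $u_1>u$ at $|Y|=L/3$ and $u_1<u$ at $|Y|=L$. We replace $u$ by a smoothed minimum of $u$ and $u_1$ on the annulus, and by $u_1$ beyond it. By Lemma~\ref{Lem: min} the new metric has $\Ric\ge0$, and (3) holds.

\smallskip
\emph{Step 4: the conical points.}
On $B_1(p)$ we have $\tau=(\eta_p(t-p),0)$. In the coordinates $e^{a(p)}(t-p)$ and $e^{b(p)}\xi$, our choice of $\eta_p$ shows that the blow-ups of $g$ at $p$ converge smoothly on annuli to
\[
g_0=e^{2s}(ds^2+h_{\Lambda,\eta}),\qquad s\in\R.
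\]
The convergence is uniform in $p$ and $R$, because the derivatives of $a$ and $b$ near $p$ are uniformly bounded. Choose $\veps'\in(0,\veps)$ such that
\[
h^-:=(1+\veps')^2h_{\Lambda,\eta}
\]
is admissible. Let $u_2(s)$ be smooth, increasing, and concave, with $u_2'=\veps'$ for $s\le0$, $u_2''<0$ on $[1,3]$, and $u_2(5/2)=0$. By \eqref{Eq: conformal}, the Ricci tensor of $e^{2u_2}g_0$ is
\[
-(n-1)u_2''\,ds^2+\Ric_{h_{\Lambda,\eta}}-\big((n-2)(1+u_2')^2+u_2''\big)h_{\Lambda,\eta}.
\]
It is nonnegative everywhere and positive on $\{1\le s\le3\}$. On $\{s\le0\}$ the metric is a cone over $h^-$.

Rescale $g$ by a large factor, independent of $p$ and $R$, and use a fixed cutoff to define a metric $g'$ equal to $g_0$ for $s\le1$ and to $g$ for $s\ge2$. If the factor is large enough, $e^{2u_2}g'$ has $\Ric\ge0$ on $\{s\le3\}$. On $\{2\le s\le3\}$ so does $g'=g$. There we replace $u_2$ by a smoothed minimum of $u_2$ and $0$. By Lemma~\ref{Lem: min} we obtain a metric with $\Ric\ge0$ that agrees with $g$ near $s=3$. This gives (2).

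Finally, the assertions on $\vol(h^\pm)$ and $C(h^\pm)$ hold because $\veps$ and $\eta$ were taken small.
\end{proof}

\section{Hausdorff dimension}\label{sec: Hausdorff}

Both parts of Theorem~\ref{Thm: Hausdorff} come from the following statement.

\begin{Thm}\label{Thm: Cantor} (Prescribed tangent cones on a Cantor set).
Let $0<\beta<2^{-n}$, and let $q_j$ be admissible metrics on $\Sp^{n-1}$ of volume $\beta v_n$, converging in the Gromov--Hausdorff sense to $Z$. There is a limit $X$ of complete $n$-manifolds with $\Ric\ge0$ and uniformly Euclidean volume growth, and a compact set $\KK\subset X$ with $\dim_\HH\KK\ge n-2$, such that both $C(Z)$ and $E_\beta$ are tangent cones at every point of $\KK$.
\end{Thm}

\begin{proof}
Take strictly increasing positive sequences $\beta_j\to\beta$ and $d_j\to n-2$. Let $h_0^-$ be the round metric of volume $\beta_0v_n$. For $j\ge1$, apply Lemma~\ref{Lem: main} with $\beta_j$ and $d_j$ to obtain $h_j^\pm$ and a constant $C_j$. We take the errors so small that $C(h_j^-)\to E_\beta$, $\vol(h_j^\pm)\to\beta v_n$, and
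\[
\vol(h_{j-1}^-)<\vol(h_j^+)<\beta v_n.
\]
Let $q_j'$ be a multiple of $q_j$ whose volume lies strictly between the first two of these numbers. It is admissible, and $q_j'\to Z$.

\smallskip
\emph{The pieces.}
Start from the $j$-th block with a large parameter $R=R_j$, and remove the region $\{r<1/(3C_j)\}$ around each conical point. Beyond the radius $2C_jR_j$, replace the outer end by the following regions, listed from the inside out:
\begin{enumerate}
\item a neck from $C(h_j^+)$ to $C(q_j')$, given by Lemma~\ref{Lem: neck};
\item an annulus of $C(q_j')$ whose radii have ratio $100j^2$;
\item a neck from $C(q_j')$ to $C(h_{j-1}^-)$;
\item an annulus of $C(h_{j-1}^-)$ whose radii have ratio at least $100j^2$.
\end{enumerate}
These regions depend on $R_j$ only through scaling. We call the resulting compact manifold a \emph{piece of generation $j$}. We rescale it so that its outer boundary is $\{r=r_j\}\subset C(h_{j-1}^-)$ and its inner boundary components are copies of $\{r=r_{j+1}\}\subset C(h_j^-)$. Here $r_1=1$ and
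\[
r_j=A_jR_jr_{j+1},
\]
where $A_j$ does not depend on any of the $R_i$. By lengthening the last annulus we arrange that $A_j\ge6^nC_j$. Having fixed all the $A_j$, we choose $R_j$ large enough for Lemma~\ref{Lem: main} and such that
\begin{equation}\label{Eq: Rj}
R_j\ge A_{j+1}^{\,nj}.
\end{equation}

\smallskip
\emph{The limit space.}
Glue a piece of generation $1$ to $\{r\ge1\}\subset C(h_0^-)$. Then glue a piece of generation $j+1$ into each hole of generation $j$, stopping at generation $l$. Fill each remaining hole using a neck to $C(h_l^-)$ from a cone over a round admissible metric of larger volume, and smooth the vertex of the latter with a concave warping function. We obtain complete smooth manifolds $M_l$ with $\Ric\ge0$. They share the same conical end, so their volume growth is uniformly Euclidean by Bishop--Gromov.

A \emph{cell of generation $j$} is the compact region of $M_l$ enclosed by the outer boundary of a piece of generation $j\le l$. Its diameter is at most $6r_j$ by Lemma~\ref{Lem: filling}. It is surrounded by a conical collar of width $r_j$, so distinct cells of generation $j$ are at distance at least $r_j$.

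The children of such a cell are indexed by the set $P$ of its block. Those indexed by $p$ and $p'$ are at distance at least $r_{j+1}|p-p'|/6$. To see this, let $\pi:\R^n\to\R^n$ be a $2$-Lipschitz map that collapses the unit ball around each point of $P$ to its center and is the identity outside the balls of radius $2$. The function $\min\{|\pi(y)-p|,2R_j\}$ is constant on each of these unit balls and outside $B_{3R_j}(0)$. By Lemma~\ref{Lem: main} (4), it extends to a function on $M_l$ which is $2e$-Lipschitz in the length unit of the block. That unit is at least $r_{j+1}$, which gives the claim.

Take base points on the boundary of the first cell. Along a subsequence, $M_l$ converges to a space $X$, and each cell converges to a compact subset of $X$, which we still call a cell. The distance bounds pass to the limit. Let $\KK$ be the set of points that lie in a cell of every generation.

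Each $x\in\KK$ is a limit of points enclosed by the annuli (2) and (4) of a piece of generation $j$, for every $j$. Apply Lemma~\ref{Lem: filling}, let $l\to\infty$, and rescale by the geometric mean of the radii of either annulus. Letting $j\to\infty$, we find that $C(Z)$ and $E_\beta$ are tangent cones at $x$.

\smallskip
\emph{The dimension.}
Let $\mathfrak m$ be the probability measure on $\KK$ that divides the mass of each cell equally among its children. Let $m_j$ be the mass of a cell of generation $j$, so that $m_{j+1}\le A_jR_j^{-d_j}m_j$. Fix $0<s<n-2$, and consider $j$ so large that $d_j\ge s+1/j$.

If $x\in\KK$ and $r_{j+1}\le r<r_j$, then $B_r(x)$ meets only one cell of generation $j$. By the distance bound and Lemma~\ref{Lem: main} (1), it meets at most $A_j(r/r_{j+1})^{d_j}$ of its children. Hence
\[
\mathfrak m(B_r(x))\le A_j^{2+d_j}\Big(\frac r{r_j}\Big)^{d_j}m_j\le b_jr^s,
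\qquad b_j:=A_j^nm_jr_j^{-s}.
\]
By \eqref{Eq: Rj}, we have $b_{j+1}\le A_{j+1}^nR_j^{s-d_j}b_j\le b_j$. So the $b_j$ are bounded, and the mass distribution principle gives $\dim_\HH\KK\ge s$.
\end{proof}

For the second part of Theorem~\ref{Thm: Hausdorff} we need a limit $Z$ that is not a sphere. Degenerations to suspensions go back to \cite{O91}; here we must also connect the metrics to the round one. Let $Q_8\subset\Sp^3$ be the quaternion group.

\begin{Pro}\label{Pro: Veronese}
For every sufficiently small $V>0$ there are admissible metrics on $\Sp^4$ of volume $V$ that converge to a space homeomorphic to the suspension of $\Sp^3/Q_8$.
\end{Pro}

\begin{proof}
View $\Sp^4$ as the unit sphere in the traceless symmetric $3\times3$ matrices, with $\Sp^3$ acting by conjugation through $SO(3)$. The principal orbits are $\Sp^3/Q_8$, and the two singular orbits are Veronese surfaces. We consider invariant metrics
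\[
dt^2+f_1^2\omega_1^2+f_2^2\omega_2^2+f_3^2\omega_3^2,\qquad 0<t<L,
\]
where $\omega_i$ is the standard left-invariant orthonormal coframe of the unit $\Sp^3$. The round metric of radius $s=3L/\pi$ has
\[
f_1=4s\sin\frac ts,\qquad f_2=4s\sin\frac{L-t}s,\qquad f_3=4s\sin\frac{L+t}s.
\]
The Ricci tensor of any such metric is diagonal, since the four directions are inequivalent representations of $Q_8$. Its radial eigenvalue is
\begin{equation}\label{Eq: radial}
-\sum_i\Big((\log f_i)''+\big((\log f_i)'\big)^2\Big),
\end{equation}
which is concave in the functions $\log f_i$. The other three eigenvalues are close to $2$ wherever the $f_i$ are $C^2$-close to $1$.

\smallskip
\emph{Two families of metrics.}
Let $K_i$ be the action fields of an orthonormal basis of the Lie algebra. Define $\hat g_L$ by adding $\sum K_i\otimes K_i$ to the inverse of the round metric of radius $s$. This is a Cheeger deformation \cite{C73}, so $\hat g_L$ is joined to the round metric through metrics of positive sectional curvature. It replaces each $f_i$ by $\psi(f_i)$, where $\psi(f):=f/\sqrt{1+f^2}$.

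Let $L\to\infty$ and dilate the normal bundle of the orbit $\{t=0\}$ by $s$. The inverse of the round metric converges smoothly to the inverse of the flat metric of the fibers, and the $K_i$ do not change. Thus $\hat g_L$ converges smoothly on compact subsets of that bundle to
\[
dt^2+F(t)^2\omega_1^2+\omega_2^2+\omega_3^2
\]
with $F(t)=\psi(4t)$. A metric of this form has Ricci eigenvalues
\begin{equation}\label{Eq: Berger}
-F''/F,\qquad 2F^2-F''/F,\qquad 4-2F^2,\qquad 4-2F^2.
\end{equation}
For $F=\psi(4t)$ they are positive, since $-F''/F=48(1+16t^2)^{-2}$. The same holds at $t=L$, with $\omega_1$ and $\omega_2$ exchanged.

Fix $t_1\ge1$ so large that the coefficients of $\hat g_L$ are $C^2$-close to $1$ on $[t_1,L-t_1]$. Modify $F=\psi(4t)$ on $[t_1,\infty)$, keeping it concave and $C^2$-close to $1$ there, so that $F''<0$ on $[t_1,t_2)$ and $F=1$ on $[t_2,\infty)$ for some $t_2$. Taking $F'$ proportional to $e^{-1/(t_2-t)}$ near $t_2$, we also get $-F''\ge c_0F'$ on $[1,\infty)$ for some $c_0>0$. For $L\ge2t_2$, let $g_L$ be the smooth metric on $\Sp^4$ with
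\[
f_1=F(t),\qquad f_2=F(L-t),\qquad f_3=1.
\]
It is a metric of the type introduced in \cite{GZ00}. By \eqref{Eq: Berger} it has $\Ric\ge0$. Its three tangential eigenvalues have a positive lower bound independent of $L$, and so does the radial one outside $[1,L-1]$.

\smallskip
\emph{The degeneration.}
Let $\zeta$ be smooth with values in $[0,1]$, vanishing near $0$ and equal to $1$ on $[1,\infty)$. For a small $\lambda\in(0,c_0)$, define $u_L\le0$ by
\[
u_L(L/2)=0,\qquad u_L'(t)=-\lambda\,\zeta(t)\zeta(L-t)\tanh\big(\lambda(t-L/2)\big).
\]
By \eqref{Eq: conformal}, passing from $g_L$ to $\tilde g_L:=e^{2u_L}g_L$ changes the Ricci tensor by $O(\lambda)$, uniformly in $L$. On $[1,L/2]$ the new radial component is
\[
-\frac{F''}F-u_L'\frac{F'}F-3u_L''\ \ge\ -3u_L''=3\lambda^2e^{2u_L},
\]
and the other half is symmetric. Thus $\Ric_{\tilde g_L}\ge3\lambda^2\tilde g_L$ for a fixed small $\lambda$. As $L\to\infty$, the two caps shrink to points, and $\tilde g_L$ converges, along with its volume, to the completion of
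\[
\cosh^{-2}(\lambda t)\,\big(dt^2+g_{\Sp^3/Q_8}\big),\qquad t\in\R.
\]
This is a suspension of $\Sp^3/Q_8$. In particular, $\nu(\tilde g_L)$ is bounded away from zero along the path $L\mapsto\tilde g_L$.

\smallskip
\emph{Connection to the round metric.}
Fix a large $L$. We interpolate between $\hat g_L$ and $g_L$ (compare \cite{BK23}) by the smooth metrics $g^\vartheta:=\hat g_L(\hat g_L^{-1}g_L)^\vartheta$, $\vartheta\in[0,1]$, for which $\log f_i$ is affine in $\vartheta$. Outside $[t_1,L-t_1]$ they have $\Ric>0$, by the smooth convergence above. On $[t_1,L-t_1]$ the tangential eigenvalues are close to $2$, and for $\vartheta<1$ the radial one is positive by the concavity of \eqref{Eq: radial}.

Choose $\vartheta_0<1$ such that $e^{2u_L}g^\vartheta$ has $\Ric>0$ for all $\vartheta\in[\vartheta_0,1]$. By Lemma~\ref{Lem: min}, the metrics $e^{2\gamma u_L}g^{\vartheta_0}$, $\gamma\in[0,1]$, have $\Ric>0$. We have thus joined the round metric to $\hat g_L$, then to $g^{\vartheta_0}$, then to $e^{2u_L}g^{\vartheta_0}$, and finally to $\tilde g_L$. On this compact path $\nu$ has a positive minimum. Hence, for small $V$, all the metrics $\tilde g_{L'}$ with $L'\ge L$ become admissible when rescaled to volume $V$.
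\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: Hausdorff}]
Both sets lie in the singular set, which has Hausdorff dimension at most $n-2$ \cite{CC97}. So only the lower bounds are needed.

For (1), apply Theorem~\ref{Thm: Cantor} with every $q_j$ round. The cone $C(Z)$ contains no line, so it is not isometric to $E_\beta$.

For (2), apply Theorem~\ref{Thm: Cantor} in dimension $5$ to the metrics of Proposition~\ref{Pro: Veronese}, and multiply the resulting space by $\R^{n-5}$. The set $\KK\times\R^{n-5}$ has Hausdorff dimension at least $n-2$. At each of its points, one tangent cone is homeomorphic to $\R^n$ and another to $\R^{n-4}\times C(\Sp^3/Q_8)$. The latter is not a manifold, because its local homology at the vertex in degree $n-2$ is $H_1(\Sp^3/Q_8)\neq0$.
\end{proof}

\section{Topological dimension}\label{sec: topological}

Let $(X,\dd,\HH^n)$ be a non-collapsed $\RCD(K,n)$ space, and let now $0\le k<n$ be arbitrary. By the countable sum theorem \cite[Theorem III 2]{HW41}, to prove Theorem~\ref{Thm: strata} it suffices to bound the dimension of $W:=\WW^k\cap B$, where $B$ is a closed ball. We first distribute the points of $W$ among sets that are thin at one scale.

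\begin{Lem}\label{Lem: thin}
For every $\eta\in(0,1)$ there are sets $W(r)\subseteq W$, $0<r\le1$, such that:
\begin{enumerate}
\item for all $q\in X$ and $s\in[\eta,1]$, the set $W(r)\cap B_r(q)$ is covered by $C(n)s^{-k}$ balls of radius $sr$;
\item for every $\varrho\in(0,1)$, each point of $W$ lies in $W(\varrho^j)$ for infinitely many $j$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\mathcal C$ be the compact class of non-collapsed $\RCD(0,n)$ cones, pointed at a vertex, whose density there is at least $\inf_B\theta>0$. The cones splitting $\R^{k+1}$ form a closed subclass. Let $\mathcal C_i$ be the compact set of cones in $\mathcal C$ at pointed Gromov--Hausdorff distance at least $1/i$ from this subclass. Write $X_{x,r}:=(X,\dd/r,x)$.

We claim that for each $i$ there is $\delta_i>0$ with the following property. If $X_{x,r}$ is $\delta_i$-close to $\mathcal C_i$, then the set
\[
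\{y\in B_{2r}(x)\,:\,X_{y,r}\text{ is $\delta_i$-close to }\mathcal C\}
\]
admits the coverings in (1). Otherwise, take counterexamples with closeness tending to zero. Along a subsequence they converge to some $(Y,o)\in\mathcal C_i$. Any limit $y$ of points of the displayed sets satisfies $(Y,y)\in\mathcal C$, so it lies in the spine of $Y$ by Lemma~\ref{Lem: jump}. The spine has dimension at most $k$. Thus the rescaled sets eventually lie within $\eta/10$ of a Euclidean ball of radius $2$ and dimension at most $k$, which gives the coverings. This proves the claim.

We may assume that $\delta_i$ is decreasing. Let $W(r)$ consist of those $x\in W$ such that $X_{x,r}$ is $\delta_i$-close to $\mathcal C_i$ for some $i$. If $W(r)\cap B_r(q)$ is nonempty, choose a point $x$ in it with the smallest possible index $i$. For every other point $y$ of this set, $X_{y,r}$ is $\delta_i$-close to $\mathcal C$. Hence (1) follows from the claim.

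Each $x\in W$ has a tangent cone in some $\mathcal C_i$. Cones are invariant under rescaling, so this cone is also a limit along a subsequence of the scales $\varrho^j$. This gives (2).
\end{proof}

\begin{Lem}\label{Lem: push}
There are $\eta,c\in(0,1)$, depending only on $K$ and $n$, such that the following holds for the sets of Lemma~\ref{Lem: thin}. Let $f:W\to\R^{k+1}$, $r\le1$, and $L>0$. Let $W'$ be the set of $x\in W(r)$ such that $f$ is $L$-Lipschitz on $W\cap B_r(x)$. Then there is an $L$-Lipschitz map $\phi:X\to\R^{k+1}$ with $|\phi|\le Lr$ and $|f+\phi|\ge cLr$ on $W'$.
\end{Lem}
\begin{proof}
Take a maximal $r$-separated subset of $W'$. By Bishop--Gromov, it splits into $N=N(K,n)$ classes, each $5r$-separated. For a point $q$ of this set let $\chi_q:=\min\{1,(2-\dd(q,\cdot)/r)_+\}$. Put $s_0:=1/2$ and $s_l:=c_1s_{l-1}^{k+1}$, where $c_1=c_1(n)\le1/2$ is small, and set $\eta:=s_N$.

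Starting from $f_0:=f$, we define
\[
f_l:=f_{l-1}-\sum_{q\text{ in class }l}\chi_qw_q,\qquad |w_q|\le s_{l-1}Lr.
\]
The $l$-th correction is $s_{l-1}L$-Lipschitz and bounded by $s_{l-1}Lr$. Since $\sum s_l\le1$, the map $f_{l-1}$ is $2L$-Lipschitz on $W'\cap B_r(q)$. By Lemma~\ref{Lem: thin} (1), the $3s_lLr$-neighborhood of $f_{l-1}(W'\cap B_r(q))$ has volume at most $C(n)s_l(Lr)^{k+1}$. For small $c_1$ this is less than the volume of a ball of radius $s_{l-1}Lr$, so we can choose $w_q$ outside that neighborhood.

Then $|f_l|\ge3s_lLr$ on $W'\cap B_r(q)$, and the later corrections add up to at most $2s_lLr$. The balls $B_r(q)$ cover $W'$, so the lemma holds with $\phi:=f_N-f$ and $c:=s_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: strata}]
A separable metric space of dimension at least $k+1$ has a continuous map to $[-1,1]^{k+1}$ with a stable value \cite[Theorem VI 2]{HW41}, that is, a value attained by all uniformly close maps. It therefore suffices to approximate every continuous $f:W\to\R^{k+1}$ uniformly by continuous maps omitting $0$. Using a partition of unity, we may assume that $f$ is locally Lipschitz.

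Put $\varrho:=c/12$, $r_j:=\varrho^j$, and $L_j:=3^j$. Start from $f_{j_0}:=f$, where $j_0$ is large. Let $f_{j+1}:=f_j+\phi_j$, where $\phi_j$ is given by Lemma~\ref{Lem: push} applied to $f_j$, $r_j$, and $L_j$. We have
\[
\sum_{i>j}|\phi_i|\le\sum_{i>j}(3\varrho)^i\le\frac c2L_jr_j .
\]
Hence $f_j$ converges uniformly to a continuous map $f_\infty$, which is as close to $f$ as we wish when $j_0$ is large.

Let $x\in W$. The map $f_j-f$ is $(L_j/2)$-Lipschitz, so $f_j$ is $L_j$-Lipschitz on $W\cap B_{r_j}(x)$ for all large $j$. By Lemma~\ref{Lem: thin} (2), we have $x\in W(r_j)$ for one such $j$. Then $|f_{j+1}(x)|\ge cL_jr_j$, and so $f_\infty(x)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: topological}]
By Theorem~\ref{Thm: strata}, it is enough to show that $\NU(X)\subseteq\WW^{n-3}$ and $\NH(X)\subseteq\WW^{n-5}$.

If $x\notin\WW^{n-3}$, every tangent cone at $x$ is the product of $\R^{n-2}$ and a two-dimensional cone without boundary. The latter is a cone over a circle, whose length is determined by $\theta(x)$. Thus the tangent cone is unique.

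If $x\notin\WW^{n-5}$, every tangent cone at $x$ has the form $\R^{n-4}\times C(Z)$, where $Z$ is a non-collapsed $\RCD(2,3)$ space without boundary whose volume is determined by $\theta(x)$. Suppose that tangent cones $\R^{n-4}\times C(Z_i)$ at $x$ converge to $Y$. Along a subsequence $Z_i\to Z$, and then $Y=\R^{n-4}\times C(Z)$. By Theorem~\ref{Thm: DP}, these cones are eventually homeomorphic to $Y$. The homeomorphism type is therefore locally constant on the connected set of tangent cones at $x$, and so $x\notin\NH(X)$.
\end{proof}

\end{document}
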